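# Cut-Matching Games with Optimal Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a cut player for the cut-matching game, on directed as well as undirected graphs, that forces edge expansion $\Omega(\log n)$ in $O(\log^{3/2} n)$ rounds. It runs in time $O(n^{1+\varepsilon})$ for any fixed $\varepsilon>0$. The number of rounds is optimal for this expansion, and the ratio $O(\sqrt{\log n})$ between rounds and expansion is the best that the game allows. This answers a question of Orecchia, Schulman, Vazirani and Vishnoi. The best ratios previously attained by efficient players were $O(\log n/\log\log n)$ in the undirected game and $O(\log n)$ in the directed game. As a consequence, $O(\log^{3/2} n)$ single-commodity max-flow computations give an $O(\sqrt{\log n})$-approximation for directed sparsest cut.

## 1 Introduction

Let $G$ be a directed graph on a set $V$ of $n$ vertices, and let $G(U,\bar U)$ be the total capacity of the arcs leaving $U\subseteq V$. The *expansion* of $G$ is
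$$\phi(G)=\min_{\emptyset\ne U\subsetneq V}\frac{G(U,\bar U)}{\min\{|U|,|\bar U|\}}.$$
The Directed Sparsest Cut problem (DSC) asks for a cut attaining this minimum. Semidefinite programming approximates it within $O(\sqrt{\log n})$ [1, 3]. The cut-matching game of Khandekar, Rao and Vazirani [7] (KRV), carried over to directed graphs by Louis [10], accesses the graph only through a few single-commodity flows. We show that the game can be played efficiently with the same approximation factor.

**The Cut-Matching Game framework.** Assume that $n$ is even. In each round the CutPlayer names a bisection $(S,\bar S)$ of $V$, and the MatchingPlayer replies with a perfect matching across it. In the directed game the reply has one matching in each direction. Suppose that the CutPlayer can force the union $H$ of $T$ replies to have expansion $\beta$. Then DSC can be approximated within $O(T/\beta)$ using $O(T)$ max-flows for each guess of the optimum. We call $T/\beta$ the *ratio* of the strategy.

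Orecchia, Schulman, Vazirani and Vishnoi [11] (OSVV) proved that every strategy has ratio $\Omega(\sqrt{\log n})$. They asked whether an efficient strategy attains this bound. With no limit on time or rounds, the bound is attained by a minimax argument applied to the structure theorem of Arora, Rao and Vazirani [3]. That fact is folklore, and we recall a remark to this effect in [12].

**Related Work.** The table lists efficient strategies.

| Strategy | Game | Rounds | Expansion | Ratio |
|---|---|---|---|---|
| KRV [7] | undirected | $\log^2 n$ | $1$ | $\log^2 n$ |
| Louis [10] | directed | $\log^2 n$ | $1$ | $\log^2 n$ |
| OSVV [11] | undirected | $\log^2 n$ | $\log n$ | $\log n$ |
| Lau, Tung, Wang [9] | directed | $\log^2 n$ | $\log n$ | $\log n$ |
| Spalding-Jamieson [14] | undirected | $\log^2 n/\log\log n$ | $\log n$ | $\log n/\log\log n$ |
| This paper | both | $\log^{3/2} n$ | $\log n$ | $\sqrt{\log n}$ |

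Khandekar, Khot, Orecchia and Vishnoi [6] reached constant expansion in $O(\log n)$ rounds with an exponential-time player. Vaughn [16] recently obtained $O(\log n)$ rounds efficiently, in a variant that discards a small part of the vertex mass. Both have ratio $O(\log n)$.

Sherman [12] showed that the MatchingPlayer can keep the second Laplacian eigenvalue of $H$ at $O(T\log\log n/\log n)$. Thus no strategy that certifies expansion by this eigenvalue can improve on [14]. Working outside the game, Sherman obtained an $O(\sqrt{\log n/\varepsilon})$-approximation from $\tilde O(n^\varepsilon)$ max-flows by chaining their flow paths. (Throughout, $\tilde O$ hides factors polylogarithmic in $n$.) Kolmogorov [8] simplified this algorithm, and Lau, Tung and Wang [9] extended it to DSC. All three use the matrix multiplicative weights framework of Arora and Kale [2].

**This work.** We give a CutPlayer that meets the lower bound of OSVV (Theorem 3.1). It also determines, up to a constant factor, the number of rounds needed for every expansion $\beta\ge\ln n$ (Corollary 3.3).

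Like its predecessors, our player maintains an embedding of $V$ and makes progress when a matching joins distant points. The obstacle is that the MatchingPlayer may have a very short reply to every bisection. Chaining turns many short matchings into violations of the triangle inequality, and these also give progress. However, the algorithms of [8, 9, 12] obtain their short matchings from flows. In the game, each such flow would cost a round.

Our observation is that the CutPlayer can produce the short matchings alone. Cuts satisfy the triangle inequality along every sequence of vertices, so the matchings being chained need not be routable in any graph. They can be found by near-neighbor search in the embedding. The player uses them to correct the embedding, without playing a round, until it finds a bisection across which *every* matching has average squared length $\Omega(1/\sqrt{\log n})$. Only this bisection is shown to the MatchingPlayer. One potential function accounts for both kinds of step.

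The potential and the use of violated path inequalities come from [2, 8, 9, 11], and we use Sherman's chaining theorem as a black box.

## 2 Review of the Cut-Matching Game framework

**The players.** A *matching across* a bisection $(S,\bar S)$ is a doubly stochastic $V\times V$ matrix $M$ such that $M_{xy}>0$ only if exactly one of $x,y$ lies in $S$. We view $M$ as a weighted directed graph. Permutation matrices give the directed game of [10], and symmetric permutation matrices give the undirected game of [7]. We allow fractional replies because flows produce them. After $T$ rounds, $H=M_1+\dots+M_T$.

Figure 1 shows how the game is used to find a sparse cut. There the MatchingPlayer returns either a matching that can be routed in $G$ with congestion $2/\alpha$, or a cut of expansion less than $\alpha$.

> 1. If $G$ is not strongly connected, output a cut of expansion $0$. Otherwise let $\alpha$ be the total capacity of $G$, and let $C$ be any cut.
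> 2. Until the CutPlayer stops:
>    - (a) Obtain a bisection $(S,\bar S)$ from the CutPlayer.
>    - (b) Call MatchingPlayer$(S,\alpha)$. As long as it returns a cut, store that cut in $C$, halve $\alpha$ and call it again.
>    - (c) Pass the returned matching to the CutPlayer.
> 3. Output $C$.
>
> Figure 1: Approximating DSC with the game

**Certifying expansion.** Let $L_{xy}=(e_x-e_y)(e_x-e_y)^T$. For a matching $M$ put
$$L_M=\tfrac12\sum_{x,y}M_{xy}L_{xy}=I-\tfrac12(M+M^T).$$
Then $0\preceq L_M\preceq 2I$. Since $M(U,\bar U)=M(\bar U,U)$, we also have $\mathbf 1_U^TL_M\mathbf 1_U=M(U,\bar U)$. Write $L_H=\sum_tL_{M_t}$.

For any sequence of vertices $p=(x_0,\dots,x_\ell)$ define
$$Q_p=L_{x_0x_\ell}-\sum_{i=1}^{\ell}L_{x_{i-1}x_i}.$$

**Lemma 2.1.** *Let $A$ be symmetric, with $A\mathbf 1=0$ and $A\preceq\frac14L_H+\sum_p\theta_pQ_p$ for some $\theta_p\ge0$. If all eigenvalues of $A$ on $\mathbf 1^\perp$ are at least $\lambda\ge 0$, then $\phi(H)\ge2\lambda$.*

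*Proof.* A cut that separates the ends of $p$ separates two consecutive vertices of $p$. Hence $\mathbf 1_U^TQ_p\mathbf 1_U\le0$, and
$$\tfrac14H(U,\bar U)\ \ge\ \mathbf 1_U^TA\mathbf 1_U\ \ge\ \lambda\frac{|U||\bar U|}{n}\ \ge\ \frac\lambda2\min\{|U|,|\bar U|\}.\qquad\square$$

**Chaining.** Let $(b_x)_{x\in V}$ be points in the unit ball of $\mathbb R^k$. A *$(\sigma,\tau)$-matching cover* assigns to each $u\in\mathbb R^k$ a set $F(u)$ of vertex-disjoint ordered pairs such that:

- $\langle b_y-b_x,u\rangle\ge\sigma$ for all $(x,y)\in F(u)$;
- $(x,y)\in F(u)$ if and only if $(y,x)\in F(-u)$;
- $\mathbf E|F(u)|\ge\tau n$ for a standard Gaussian $u$.

A *chain* of $(u_1,\dots,u_\ell)$ is a sequence $(x_0,\dots,x_\ell)$ with $(x_{i-1},x_i)\in F(u_i)$ for every $i$. Two different chains differ in every position, so there are at most $n$ of them.

**Theorem 2.2** (Sherman [12, Theorem 2.3 of the arXiv version]). *For all $\sigma,\tau>0$ there are constants $c_1,c_2,c_3>0$ with the following property. For each integer $1\le R\le c_1\sqrt{\ln n}$ there is a distribution $\mathcal D_R$ on sequences of at most $R$ vectors in $\mathbb R^k$, which can be sampled in time $\mathrm{poly}(R,k)$. For every $(\sigma,\tau)$-matching cover, the expected number of chains of a sample from $\mathcal D_R$ that satisfy*
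$$\|b_{x_0}-b_{x_\ell}\|^2\ge c_2R^2/\ln n$$
*is at least $e^{-c_3R^2}n$.*

## 3 The Algorithm

We assume that $n$ exceeds an absolute constant, and we count arithmetic operations on reals at unit cost.

The CutPlayer maintains a matrix $A$ of the form in Lemma 2.1, starting from $A=0$. Let $\Pi$ be the orthogonal projection onto $\mathbf 1^\perp$. The *potential* and the *embedding* of $A$ are
$$\psi(A)=\mathrm{tr}(\Pi e^{-A}),\qquad w_x=\sqrt{n/\psi(A)}\;\Pi e^{-A/2}e_x .$$
Initially $\psi=n-1$. Once $\psi\le1/n$, Lemma 2.1 applies with $\lambda=\ln n$.

Call a family of vectors $(v_x)_{x\in V}$ *normalized* if $\sum_xv_x=0$ and $\sum_x\|v_x\|^2=n$. The embedding is normalized. A *sketch* of $A$ is a normalized family in dimension $k=O(\log n)$ with
$$\tfrac12\|w_x-w_y\|^2\le\|v_x-v_y\|^2\le2\|w_x-w_y\|^2\qquad\text{for all }x,y.\tag{1}$$
The *length* of a matching is
$$\mathrm{len}_v(M)=\frac1{2n}\sum_{x,y}M_{xy}\|v_x-v_y\|^2 .$$

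**Parameters.** Let $1/\ln\ln n\le\varepsilon\le1$, $\eta=\varepsilon/6$ and $\delta=1/20000$. Take $c_1,c_2,c_3$ from Theorem 2.2 for $\sigma=1/1280$ and $\tau=\delta/40$. Set
$$R=\Big\lfloor\min\{c_1,c_3^{-1/2}\}\sqrt{\eta\ln n}\Big\rfloor,\qquad \Lambda=\min\Big\{1,\frac{c_2R^2}{\ln n}\Big\},\qquad D=\sqrt{\frac{\Lambda}{32R}},$$
$$r=\frac{\eta D}{52},\qquad\Delta=\delta r^2,\qquad\gamma=\frac{\Lambda n^{-\eta}}{8}.$$
Then
$$e^{-c_3R^2}\ge n^{-\eta},\qquad\Lambda=\Theta(\varepsilon),\qquad\Delta=\Theta\big(\varepsilon^{5/2}/\sqrt{\log n}\big),\qquad \Delta\le\tfrac12.\tag{2}$$

There are two ways to make progress on a sketch $(v_x)$.

- A *long bisection* is a bisection such that every matching $M$ across it has $\mathrm{len}_v(M)\ge\Delta$.
- A *violation* is a set $\mathcal P$ of between $n^{1-\eta}/2$ and $n$ sequences, each of at most $R$ steps, such that $\|\sum_{p\in\mathcal P}Q_p\|\le4R$ and every $(x_0,\dots,x_\ell)\in\mathcal P$ satisfies
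$$\|v_{x_0}-v_{x_\ell}\|^2\ge\Lambda,\qquad\sum_{i=1}^\ell\|v_{x_{i-1}}-v_{x_i}\|^2\le\Lambda/8.\tag{3}$$

The procedure Search, described below, finds one of the two.

> Set $A=0$ and $s=0$. While $s<2\ln n$:
>
> 1. Compute a sketch $(v_x)$ of $A$ and run Search on it.
> 2. If Search returns a bisection, *play a round* with it, and let $M$ be the reply. Take a Laplacian $\tilde L$ with $\tilde O(n)$ nonzero entries and $\frac12L_M\preceq\tilde L\preceq L_M$. Add $\tilde L/4$ to $A$, and add $\Delta/32$ to $s$.
> 3. If Search returns a violation $\mathcal P$, *make a correction*. Add $\frac{\gamma}{32R^2}\sum_{p\in\mathcal P}Q_p$ to $A$, and add $\frac{\gamma^2}{64R^2}$ to $s$.
>
> Figure 2: CutPlayer

If $M$ is integral we take $\tilde L=L_M$. Otherwise spectral sparsification [15] gives $\tilde L$ with probability at least $1-n^{-3}$, in time nearly linear in the support of $M$.

Search uses a *cluster family*. This is a family of subsets of $V$, of total size $\tilde O(n^{1+\eta})$, with two properties:

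- **(C1)** if $x$ and $y$ share a cluster, then $\|v_x-v_y\|\le D$;
- **(C2)** if $\|v_x-v_y\|\le r$, then $x$ and $y$ share a cluster.

Lemma A.1 constructs one. Let $N(z)$ be the union of the clusters containing $z$, and let $N(P)=\bigcup_{z\in P}N(z)$. Note that $z\in N(z)$, and that $x\in N(z)$ if and only if $z\in N(x)$.

Let $V_0=\{x:\|v_x\|\le160\}$. For $u\in\mathbb R^k$ put
$$U^{\pm}(u)=\{x\in V_0:\ \pm\langle u,v_x\rangle\ge1/16\}.$$
We define $F(u)$ greedily. Go through the vertices $z$ in a fixed order. While $N(z)$ contains both an unpaired vertex of $U^-(u)$ and an unpaired vertex of $U^+(u)$, take the first vertex $x$ of the former kind and the first vertex $y$ of the latter kind, and add $(x,y)$ to $F(u)$. Here "first" refers to a fixed list obtained by concatenating the clusters that contain $z$.

Let $P^\pm(u)\subseteq U^\pm(u)$ be the vertices left unpaired. Call $u$ *separating* if both sets have at least $\delta n$ vertices.

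> 1. If $\big(\frac1n\sum_x\|v_x\|\big)^2\le\frac12$, return the bisection in which $S$ consists of the $n/2$ vertices of smallest norm.
> 2. Build a cluster family.
> 3. Sample $\lceil200\ln n\rceil$ standard Gaussian vectors. If some sample $u$ is separating, choose $P\in\{P^-(u),P^+(u)\}$ with $|N(P)|\le n/2$, and return any bisection with $S\supseteq N(P)$.
> 4. Repeat $\lceil10n^\eta\ln n\rceil$ times: draw a sample from $\mathcal D_R$, and let $\mathcal P$ be the set of its chains with $\|v_{x_0}-v_{x_\ell}\|^2\ge\Lambda$. If $|\mathcal P|\ge n^{1-\eta}/2$, return $\mathcal P$.
> 5. Abort.
>
> Figure 3: Search

> 1. Divide all capacities of $G$ by $\alpha$. Join a new source to each vertex of $S$, and each vertex of $\bar S$ to a new sink, by arcs of capacity $1$. Compute a maximum flow. Do the same with $S$ and $\bar S$ exchanged.
> 2. If either flow has value less than $n/2$, return the vertices of $V$ on the source side of its minimum cut.
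> 3. Otherwise decompose both flows into paths. Return $M$, where $M_{xy}$ is the flow on the paths that enter $G$ at $x$ and leave it at $y$.
>
> Figure 4: MatchingPlayer$(S,\alpha)$, as in [7, 10]

Our main theorem concerns the game itself, and makes no assumption on how the replies are produced.

**Theorem 3.1.** *The CutPlayer of Figure 2 plays $O(\varepsilon^{-5/2}\log^{3/2}n)$ rounds. Against every MatchingPlayer, including one that sees all random choices made so far, it achieves $\phi(H)\ge2\ln n$ with probability at least $1-1/n$. Its total running time is $O(n^{1+\varepsilon})$, plus time nearly linear in the size of the replies.*

For constant $\varepsilon$ the ratio is $O(\sqrt{\log n})$. For $\varepsilon=1/\ln\ln n$ the time is $n^{1+o(1)}$ and the ratio is $O(\sqrt{\log n}\,(\log\log n)^{5/2})$.

**Corollary 3.2.** *Fix $\varepsilon>0$. For graphs with $m$ arcs and integer capacities in $[1,W]$, there is a randomized $O(\sqrt{\log n})$-approximation algorithm for* DSC *that uses $O(\log^{3/2}n+\log W)$ max-flow computations in total. It spends $\tilde O(m)$ additional time per flow and $O(n^{1+\varepsilon})$ time otherwise.*

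**Corollary 3.3.** *For every $\beta\ge\ln n$, the number of rounds needed to force expansion $\beta$ is $\Theta(\beta\sqrt{\log n})$, in both the directed and the undirected game.*

## 4 Analysis

### 4.1 Analysis of the CutPlayer

The proof of Theorem 3.1 rests on three lemmas.

**Lemma 4.1.** *Let $(v_x)$ be a sketch of $A$. A round played with a long bisection multiplies $\psi$ by at most $1-\Delta/32$. A correction made with a violation multiplies $\psi$ by at most $1-\gamma^2/(64R^2)$.*

**Lemma 4.2.** *Suppose that $A$ has at most $Z$ nonzero entries and $\|A\|\le a$, where $Z\ge n$ and $a\ge1$ are given. Then a sketch of $A$ can be computed in time $\tilde O(aZ)$, with probability at least $1-n^{-3}$.*

**Lemma 4.3.** *On any normalized family in dimension $O(\log n)$, Search runs in time $\tilde O(n^{1+2\eta})$. With probability at least $1-n^{-3}$ it returns a long bisection or a violation.*

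*Proof of Theorem 3.1.* By the stopping rule, the numbers of rounds and of corrections are at most
$$T=\Big\lceil\frac{64\ln n}{\Delta}\Big\rceil=O(\varepsilon^{-5/2}\log^{3/2}n)\qquad\text{and}\qquad J=\Big\lceil\frac{128R^2\ln n}{\gamma^2}\Big\rceil=\tilde O(n^{2\eta}).$$
In particular $T+J\le n$.

Each iteration uses fresh randomness. Conditioned on the past, its sketch, its call to Search and its sparsifier all succeed with probability at least $1-3n^{-3}$. A long bisection is long for every reply, so the MatchingPlayer gains nothing from seeing the random choices. Hence all iterations succeed with probability at least $1-1/n$.

In that event, Lemma 4.1 gives $\psi(A)\le(n-1)e^{-s}$ throughout. At the end $\psi(A)\le1/n$, so all eigenvalues of $A$ on $\mathbf 1^\perp$ are at least $\ln n$. Since $\tilde L\preceq L_M$ in every round, Lemma 2.1 gives $\phi(H)\ge2\ln n$.

It remains to bound the time. Each iteration adds $\tilde O(n)$ nonzero entries to $A$, so $A$ has $\tilde O(n^{1+2\eta})$ of them. Also
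$$\|A\|\le\frac T2+\frac{J\gamma}{8R}=\tilde O(n^\eta).$$
By Lemmas 4.2 and 4.3, an iteration takes time $\tilde O(n^{1+3\eta})$ apart from sparsification. The total is $\tilde O(n^{1+5\eta})=O(n^{1+\varepsilon})$. $\square$

We now turn to the lemmas.

*Proof of Lemma 4.1.* Let $X=\Pi e^{-A}/\psi(A)$ and write $\langle B,X\rangle=\mathrm{tr}(BX)$. Then $X\succeq0$, $\mathrm{tr}\,X=1$ and
$$\langle L_{xy},X\rangle=\|w_x-w_y\|^2/n.$$
Let $B$ be symmetric with $B\mathbf 1=0$ and $\|B\|\le1$. The Golden–Thompson inequality on $\mathbf 1^\perp$, together with $e^{-B}\preceq I-B+B^2$, gives
$$\psi(A+B)\le\mathrm{tr}(\Pi e^{-A}e^{-B})\le\psi(A)\big(1-\langle B,X\rangle+\langle B^2,X\rangle\big).\tag{4}$$

In a round, $B=\tilde L/4$ satisfies $0\preceq B\preceq I/2$, so $B^2\preceq B/2$. By (1),
$$\langle B,X\rangle\ge\tfrac18\langle L_M,X\rangle=\tfrac18\,\mathrm{len}_w(M)\ge\tfrac1{16}\,\mathrm{len}_v(M)\ge\frac\Delta{16}.$$
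The factor in (4) is therefore at most $1-\Delta/32$.

In a correction, $B=\theta Q$ with $Q=\sum_{p\in\mathcal P}Q_p$ and $\theta=\gamma/(32R^2)$. Thus $\|B\|\le\gamma/(8R)\le1$. By (1) and (3), each $p\in\mathcal P$ has
$$\langle Q_p,X\rangle\ge\frac1n\Big(\frac\Lambda2-\frac\Lambda4\Big).$$
Summing over $\mathcal P$ gives $\langle Q,X\rangle\ge\gamma$. The factor in (4) is at most
$$1-\theta\gamma+16\theta^2R^2=1-\frac{\gamma^2}{64R^2}.\qquad\square$$

*Proof of Lemma 4.2.* This is the method of [2]. Let $g$ be the Taylor polynomial of $e^{-t/2}$ of degree $q-1$, where $q=\lceil10a\rceil$. For $|t|\le a$,
$$\frac{|g(t)-e^{-t/2}|}{e^{-t/2}}\le e^{a}\frac{(a/2)^q}{q!}\le e^a\Big(\frac e{20}\Big)^{10a}<0.01 .$$
Hence $\|g(A)f\|^2=(1\pm0.03)\|e^{-A/2}f\|^2$ for every vector $f$.

Let $\Gamma$ be a $k\times n$ standard Gaussian matrix. Let $v_x$ be column $x$ of $\Gamma\,\Pi\, g(A)$, with all columns scaled by a common factor so that $\sum_x\|v_x\|^2=n$. Computing these vectors takes $O(kq)$ multiplications by $A$. They sum to zero because $A\mathbf 1=0$.

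By the Johnson–Lindenstrauss lemma, for a suitable $k=O(\log n)$ the map $\Gamma/\sqrt k$ preserves the squared norms of all the vectors $g(A)(e_x-e_y)$ within $1\pm0.1$, with probability at least $1-n^{-3}$. The ratios $\|v_x-v_y\|^2/\|w_x-w_y\|^2$ are then within a factor $2$ of each other. Both families are normalized, so their squared distances have the same sum. Every ratio therefore lies in $[\frac12,2]$. $\square$

*Proof of Lemma 4.3.* Write $\rho_x=\|v_x\|$ and $\bar\rho=\frac1n\sum_x\rho_x$.

*Step 1 returns a long bisection.* Sorting by norm is also used in [14]. Let $\mu$ be a number lying between the norms in $S$ and those in $\bar S$. If $x$ and $y$ are on opposite sides, then
$$\|v_x-v_y\|^2\ge(\rho_x-\rho_y)^2\ge(\rho_x-\mu)^2+(\rho_y-\mu)^2 .$$
So every matching across the bisection has
$$\mathrm{len}_v(M)\ge\frac1n\sum_x(\rho_x-\mu)^2\ge1-\bar\rho^2\ge\frac12\ge\Delta.$$

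From now on assume that $\bar\rho^2>1/2$. By Lemma A.1, Step 2 produces a family satisfying (C1) and (C2) with probability at least $1-2n^{-4}$. Fix such a family. Then $F(u)$ depends only on $u$.

*If Step 3 returns, its bisection is long.* First, $N(P^-(u))$ and $N(P^+(u))$ are disjoint. Indeed, if $z$ were in both, then $N(z)$ would contain a vertex of each sign that was never paired, and the loop at $z$ would not have ended. So one of these two sets has at most $n/2$ vertices, and the choice of $P$ is possible.

Now let $x\in P$ and $y\in\bar S$. Then $y\notin N(x)$, so $\|v_x-v_y\|>r$ by (C2). In any matching across the bisection, the arcs with an end in $P$ have total weight $2|P|$. Hence
$$\mathrm{len}_v(M)\ge|P|r^2/n\ge\delta r^2=\Delta.$$

*The sets $U^\pm(u)$ are often large.* For a standard Gaussian $u$ put
$$t_x=\langle u,v_x\rangle,\qquad Y_1=\frac1n\sum_x|t_x|,\qquad Y_2=\frac1n\sum_xt_x^2 .$$
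We have $\mathbf EY_1=\sqrt{2/\pi}\,\bar\rho>0.56$ and $\mathbf EY_1^2\le\mathbf EY_2=1$. By Cauchy–Schwarz,
$$\mathbf EY_1\le\tfrac14+\sqrt{\Pr[Y_1\ge\tfrac14]},$$
so $\Pr[Y_1\ge\frac14]>0.09$. By Markov's inequality, $\Pr[Y_2>25]\le0.04$. Thus $Y_1\ge\frac14$ and $Y_2\le25$ hold together with probability at least $1/20$. Call such a vector $u$ *good*.

Let $u$ be good, and let $\nu$ be the fraction of vertices with $t_x\ge1/16$. Since $\sum_xt_x=0$,
$$\frac18\le\frac{Y_1}{2}=\frac1n\sum_x\max\{t_x,0\}\le\frac1{16}+\sqrt{\nu Y_2}.$$
Hence $\nu\ge1/6400$. The same holds for $-u$. At most $n/160^2$ vertices lie outside $V_0$, so
$$|U^\pm(u)|\ge\frac n{6400}-\frac n{25600}\ge2\delta n\qquad\text{for every good }u.\tag{5}$$

*Step 3 or Step 4 returns.* If a Gaussian $u$ is separating with probability at least $1/40$, then Step 3 returns with probability at least $1-n^{-5}$.

Otherwise $u$ is good and not separating with probability at least $1/40$. For such $u$, (5) gives $|F(u)|\ge\delta n$. Therefore $\mathbf E|F(u)|\ge\delta n/40$. Replacing $u$ by $-u$ exchanges $U^-$ and $U^+$, and the greedy rule then forms the same pairs, reversed. Also $\langle v_y-v_x,u\rangle\ge1/8$ for every $(x,y)\in F(u)$.

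Put $b_x=v_x/160$ for $x\in V_0$ and $b_x=0$ otherwise. We have shown that $F$ is a $(1/1280,\delta/40)$-matching cover for $(b_x)$. Only vertices of $V_0$ are paired, and on $V_0$ the distances in $(v_x)$ are at least those in $(b_x)$. By Theorem 2.2 and (2), each trial in Step 4 has $\mathbf E|\mathcal P|\ge n^{1-\eta}$.

Since $|\mathcal P|\le n$, a trial succeeds with probability at least $n^{-\eta}/2$. So Step 4, if reached, returns with probability at least $1-n^{-5}$.

*If Step 4 returns, $\mathcal P$ is a violation.* The two vertices of a pair in $F(u)$ lie in a common set $N(z)$, so they are at distance at most $2D$ by (C1). The squared steps of a chain thus sum to at most $4D^2R=\Lambda/8$. This proves (3).

For each $i$, the $i$-th steps of the chains are distinct pairs of $F(u_i)$. These pairs are vertex-disjoint, so their Laplacian has norm at most $2$. Each vertex starts at most one chain and ends at most one, so the Laplacian of the end pairs has norm at most $4$. Hence
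$$-2R\,I\preceq\sum_{p\in\mathcal P}Q_p\preceq4I,$$
and the norm is at most $4R$.

The total failure probability is at most $2n^{-4}+n^{-5}\le n^{-3}$.

*Running time.* To compute $F(u)$, keep one pointer per sign in each cluster. It skips vertices that are paired or lie outside the corresponding set $U^\pm(u)$. While processing $z$, keep one pointer per sign in the list of clusters containing $z$. It skips clusters that are exhausted for that sign.

No pointer moves backwards, so computing $F(u)$ takes time $\tilde O(n^{1+\eta})$. The same bound holds for $N(P^\pm(u))$. Search computes $F(u)$ for $\tilde O(n^\eta)$ vectors $u$. $\square$

### 4.2 Analysis of the MatchingPlayer

The following lemma is standard [7, 10].

**Lemma 4.4.** *MatchingPlayer$(S,\alpha)$ returns either a cut of expansion less than $\alpha$, or a matching $M$ across $(S,\bar S)$ with $M(U,\bar U)\le\frac2\alpha G(U,\bar U)$ for all $U$.*

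*Proof.* Suppose that the flow from $S$ to $\bar S$ has value less than $n/2$, and let $U$ be the returned set. Then
$$|S\setminus U|+|\bar S\cap U|+G(U,\bar U)/\alpha<n/2 .$$
It follows that
$$G(U,\bar U)/\alpha<\min\{|S\cap U|,|\bar S\setminus U|\}\le\min\{|U|,|\bar U|\}.$$
In particular both sides are nonempty. The other flow is treated in the same way.

If both flows have value $n/2$, then $M$ is doubly stochastic. Every path that starts in $U$ and ends in $\bar U$ uses an arc leaving $U$. Each of the two flows places at most $G(U,\bar U)/\alpha$ on these arcs. $\square$

*Proof of Corollary 3.2.* Run Figure 1 on a strongly connected graph. By Lemma 4.4, the stored cut $C$ always has expansion at most $2\alpha$. A cut is returned only while $\alpha>\phi(G)\ge2/n$, so $\alpha$ is halved $O(\log(nW))$ times. This gives the stated number of flows. The ends of the flow paths can be found in time $\tilde O(m)$ per flow using dynamic trees [12, 13].

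Let $\alpha$ be the final value. Since $\alpha$ never increases, Lemma 4.4 gives $H(U,\bar U)\le\frac{2T}\alpha G(U,\bar U)$ for all $U$. By Theorem 3.1, $\phi(G)\ge\alpha\ln n/T$ with probability at least $1-1/n$. The expansion of $C$ is then at most
$$\frac{2T}{\ln n}\,\phi(G)=O(\sqrt{\log n})\,\phi(G).\qquad\square$$

*Proof of Corollary 3.3.* Take $\varepsilon=1$ in Theorem 3.1. With integral replies the game is finite and has perfect information. Since no MatchingPlayer is sure to prevent expansion $2\ln n$ within $T$ rounds, some CutPlayer is sure to achieve it.

Play that strategy $\lceil\beta/(2\ln n)\rceil$ times and use $\phi(H+H')\ge\phi(H)+\phi(H')$. This gives the upper bound. The lower bound is Lemma A.2. $\square$

## 5 Conclusions

The best ratio of the cut-matching game is $\Theta(\sqrt{\log n})$, and one efficient player attains it in both the directed and the undirected game. Two questions remain open.

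The first is whether this ratio can be attained in $\tilde O(n)$ time. Our player pays a factor $n^{\Theta(\varepsilon)}$ both for near-neighbor search and for chaining.

The second is the number of rounds needed for expansion $1\ll\beta\ll\log n$. By [6, 11] and Theorem 3.1, it lies between $\Omega(\log n+\beta\sqrt{\log n})$ and $O(\min\{\beta\log n,\log^{3/2}n\})$. In particular, we do not know whether $O(\log n)$ rounds can force expansion $\Omega(\sqrt{\log n})$.

## A Appendix

The cluster family comes from locality-sensitive hashing [4, 5].

**Lemma A.1.** *Given $n$ vectors in dimension $O(\log n)$, one can compute in time $\tilde O(n^{1+\eta})$ a family of total size $\tilde O(n^{1+\eta})$ that satisfies (C1) and (C2) with probability at least $1-2n^{-4}$.*

*Proof.* Let $h(v)=\lfloor2\langle g,v\rangle/D+\xi\rfloor$, where $g$ is a standard Gaussian vector and $\xi$ is uniform in $[0,1]$. For points $v,v'$ at distance $t>0$,
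$$\Pr[h(v)\ne h(v')]\le\frac2D\,\mathbf E|\langle g,v-v'\rangle|\le\frac{2t}D,$$
$$\Pr[h(v)=h(v')]\le\Pr\Big[|\langle g,v-v'\rangle|<\frac D2\Big]\le\frac D{2t}.$$

Partition $V$ according to the values of $q=\lceil8\log_2n\rceil\le13\ln n$ independent copies of $h$. A pair at distance more than $D$ lies in one part with probability at most $n^{-8}$. A pair at distance at most $r$ lies in one part with probability at least
$$(1-2r/D)^q\ge e^{-4rq/D}\ge n^{-\eta}.$$

Take as clusters all parts of $\lceil6n^\eta\ln n\rceil$ independent partitions. A union bound over pairs and partitions shows that (C1) fails with probability at most $n^{-4}$. A pair at distance at most $r$ is split by every partition with probability at most $n^{-6}$. So (C2) also fails with probability at most $n^{-4}$. $\square$

The lower bound is due to OSVV [11]. We include a short proof.

**Lemma A.2.** *Let $d=\lfloor\log_2n\rfloor$. There is a MatchingPlayer with symmetric integral replies that ensures $\phi(H)\le2T/\sqrt d$ after $T$ rounds, for every $T$.*

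*Proof.* Place the vertices on $\{0,1\}^d$, one or two at each point. Given $(S,\bar S)$, reply with a perfect matching of least total Hamming length, used in both directions.

By Kantorovich duality, this least length equals $\sum_{x\in S}f(x)-\sum_{x\in\bar S}f(x)$ for some $1$-Lipschitz function $f$ on the cube. Since $|S|=|\bar S|$, we may assume that $f$ has mean zero on the cube. The Efron–Stein inequality gives $\mathrm{Var}f\le d/4$. So the length is at most
$$\sum_{x\in V}|f(x)|\le2\cdot2^d\sqrt{\mathrm{Var}f}\le2^d\sqrt d .$$

Let $U_i$ be the set of vertices whose $i$-th coordinate is $0$. The sum $\sum_iH(U_i,\bar U_i)$ equals the total length of the $T$ undirected matchings. Hence $H(U_i,\bar U_i)\le T2^d/\sqrt d$ for some $i$. Both sides of this cut have at least $2^{d-1}$ vertices. $\square$
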